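\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{conj}[theorem]{Conjecture}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lem}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathcal H}
\newcommand{\CC}{\mathcal C}
\newcommand{\RR}{\mathcal R}
\newcommand{\al}{\alpha}
\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\La}{\Lambda}
\newcommand{\bra}{\langle}
\newcommand{\ket}{\rangle}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\wt}{\operatorname{wt}}
\let\leq\leqslant
\let\geq\geqslant

\begin{document}

\title[A Shapiro theorem for reductive groups]
{A Shapiro theorem for all reductive groups\\ and all representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

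\begin{abstract}
Take a reductive group, any representations $N_1,\dots,N_n$ of it, and real
numbers $z_1,\dots,z_n$. On a Cartan subalgebra, divide the product of all
roots by the product of the determinants of $t-z_s$ on $N_s$. We prove that
every isolated critical point of this function is nondegenerate, and that its
Weyl group orbit is stable under complex conjugation.

For a product of general linear groups acting on a chain of matrices, this is
the Bethe ansatz form of the B. and M. Shapiro conjecture, proved by Mukhin,
Tarasov and Varchenko. For a torus, it follows from Varchenko's theorem on real
arrangements of hyperplanes.

Our proof needs neither an integrable model nor a Wronski map. It rests on the
positivity of a bilinear form on chambers, which we obtain by counting points
over finite fields.

Appendix A gives conditions under which all critical points are isolated, and
constructs Bethe vectors. Appendix B contains a conjecture for arbitrary finite
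reflection groups.
\end{abstract}

\maketitle

\section{Reality of critical orbits}

\subsection{Statement of the result}
\label{statement}
Let $G$ be a connected complex reductive group with a maximal torus $S$ and
Weyl group $W$. Let $V$ be the real span of the cocharacters of $S$, and
$r=\dim V$. Then $V_\C=V\otimes\C$ is a Cartan subalgebra, with the complex
conjugation $t\mapsto\bar t$. Fix a $W$-invariant inner product $(\,,\,)$ and
orthonormal coordinates on $V$.

For a finite-dimensional representation $N$ of $G$, let $\wt N$ be the multiset
of its nonzero weights, regarded as linear functions on $V$. For the adjoint
representation, this is the set of roots $R$.

Choose the following data:
\begin{enumerate}
\item[$\bullet$] representations $N_1,\dots,N_n$ of $G$,
\item[$\bullet$] real numbers $z_1,\dots,z_n$, not necessarily distinct,
\item[$\bullet$] a real $W$-invariant linear function $\xi$ on $V$,
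\item[$\bullet$] a $W$-invariant positive semidefinite symmetric bilinear form
$Q$ on $V$.
\end{enumerate}
The basic case is $\xi=0$, $Q=0$. We call
\begin{equation}
\label{master}
\Phi(t)\ =\ e^{\xi(t)+Q(t,t)/2}\ \prod_{\al\in R}\al(t)\
\prod_{s=1}^n\ \prod_{\rho\in\wt N_s}\bigl(\rho(t)-z_s\bigr)^{-1}
\end{equation}
{\it the master function} of these data. Let $U\subset V_\C$ be the set where
all the functions $\al$ and $\rho-z_s$ in \eqref{master} are nonzero.
{\it A critical point} is a point $t\in U$ at which $d\log\Phi=0$, that is,
\begin{equation}
\label{BAE}
\xi\,+\,Q(t,\,\cdot\,)\,+\,\sum_{\al\in R}\frac{\al}{\al(t)}\ =\
\sum_{s=1}^n\ \sum_{\rho\in\wt N_s}\frac{\rho}{\rho(t)-z_s}\ .
\end{equation}
Both $W$ and complex conjugation act on the set of critical points. Denote by
$\Hess(t)$ the determinant of the matrix of second derivatives of $\log\Phi$.

\begin{theorem}
\label{main}
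If $t$ is an isolated critical point of $\Phi$, then $\bar t\in Wt$, and
$\Hess(t)$ is a positive real number.
\end{theorem}

Thus every real $W$-invariant polynomial takes a real value at $t$. The point
$t$ itself need not be real, as the function $t^2e^{t^2/2}$ for $SL_2$ shows.
If $Q$ is positive definite, then every critical point is isolated. The same
holds for $\xi=0$, $Q=0$ if sufficiently many of the $N_s$ are faithful, see
Lemma \ref{finite}.

\medskip

Two kinds of special cases are known. If $G$ is a torus, the statement is
contained in Varchenko's theorem on real arrangements with positive exponents
\cite{V2}. In that case $\log|\Phi|$ is convex on every chamber. The factors
$\al(t)$ destroy this convexity.

If $G$ is a product of general linear groups, and the $N_s$ are vector
representations and spaces of matrices arranged along a Dynkin diagram, then
\eqref{BAE} is the system of Bethe ansatz equations of the Gaudin model. For
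diagrams of type $A$, the reality of the orbits is a form of the B. and M.
Shapiro conjecture. It was proved by Eremenko and Gabrielov for $A_1$
\cite{EG}, and by Mukhin, Tarasov and Varchenko in general \cite{MTV1}. For
transversality see \cite{MTV2}, for a topological proof see \cite{LP}, and for
a positivity refinement see \cite{KP}. For the Gaudin models of other simple
Lie algebras see \cite{FFR, R, IKR}.

These works use the Wronski map or the Gaudin Hamiltonians, and we know of no
way to apply their methods to a general pair of a group and a representation.
For such a pair, equations \eqref{BAE} are a Gaudin type degeneration of the
vacuum equations which Nekrasov and Shatashvili associate with a gauge theory
\cite{NS}.

\subsection{Examples}
Let $G=GL_l$ and $N_s=\bigwedge^{k_s}\C^l$. For $b\in\R$ and $c\geq0$ we get
the equations
$$
b+c\,t_i+\sum_{j\neq i}\frac2{t_i-t_j}\ =\ \sum_{s=1}^n\
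\sum_{J\ni i,\ |J|=k_s}\ \frac1{\sum_{j\in J}t_j-z_s}\ ,\qquad i=1,\dots,l\,.
$$
For every isolated solution, the polynomial $y(x)=\prod_i(x-t_i)$ has real
coefficients. The theorem of \cite{EG} corresponds to $b=c=0$ and
$k_1=\dots=k_n=1$.

Take instead $n$ copies of $\C^l$, and one copy of the adjoint representation
with a real parameter $z_0\neq0$. Let $\xi=0$, $Q=0$. A point of $U$ is
critical if and only if the function
$$
\frac{y(x-z_0)\,y(x+z_0)}{y(x)^2}\ \prod_{s=1}^n(x-z_s)
$$
has a rational antiderivative. Again every isolated solution $y$ is real. More
generally, one can take any quiver, with loops and multiple arrows, and put an
independent real parameter on every arrow.

Theorem \ref{main} applies equally to the space
$\C^{l_1}\otimes\C^{l_2}\otimes\C^{l_3}$, to spinor representations, and to all
representations of the exceptional groups.

\subsection{Groups over finite fields}
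\label{finite fields}
We prove a stronger statement, in which roots may have multiplicities.

Let $k$ be a finite field, $G$ a connected reductive group over $k$, and
$S\subset G$ a maximal $k$-split torus. Let $V$ be the real span of the
cocharacters of $S$, and $W$ the relative Weyl group. For an algebraic
representation $N$ of $G$ over $k$, let $\wt N$ be the multiset of nonzero
weights of $S$ on $N$. Let $R$ be this multiset for the adjoint representation.
The group $W$ is generated by the reflections in the kernels of the roots
$\al\in R$, and acts simply transitively on the Weyl chambers. We use
\cite[Sections 16, 20, 21]{B} as a reference for the structure of $G$.

Define $\Phi$, $U$ and $\Hess$ as in Section \ref{statement}, with
representations $N_1,\dots,N_n$ over $k$. The data $z_s,\xi,Q$ are still real,
and $\Phi$ is still a function on $V_\C$.

\begin{theorem}
\label{main finite}
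The conclusion of Theorem \ref{main} holds for the master functions of
connected reductive groups over finite fields.
\end{theorem}

Theorem \ref{main} is a special case of Theorem \ref{main finite}. Indeed, a
complex reductive group has the same root datum as a split group over $k$, and
each of its representations has the same character as a direct sum of Weyl
modules of that split group, see \cite[Part II]{J}.

\medskip

Nonsplit groups give the master functions of \cite{SV} for Cartan matrices
which are not symmetric. Let $\mathfrak g$ be a symmetrizable Kac--Moody
algebra with simple roots $\beta_1,\dots,\beta_m$ and
$(\beta_i,\beta_j)=d_ia_{ij}$, where $(a_{ij})$ is the Cartan matrix and the
$d_i$ are positive integers. Let $\La_1,\dots,\La_n$ be dominant integral
weights, and $l_1,\dots,l_m$ nonnegative integers. Consider the function
\begin{equation}
\label{KM}
\prod_{i,\,a,\,s}(t^{(i)}_a-z_s)^{-(\La_s,\beta_i)}
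\prod_{i,\ a<b}(t^{(i)}_a-t^{(i)}_b)^{(\beta_i,\beta_i)}
\prod_{i<j,\ a,\,b}(t^{(i)}_a-t^{(j)}_b)^{(\beta_i,\beta_j)}
\end{equation}
of the variables $t^{(i)}_a$, $a=1,\dots,l_i$.

\begin{cor}
\label{cor KM}
If $z_1,\dots,z_n$ are real, then every isolated critical point of \eqref{KM}
is nondegenerate, and the polynomials $\prod_a(x-t^{(i)}_a)$ are real.
\end{cor}

\begin{proof}
Let $k_d$ be the extension of $k$ of degree $d$. Let $G$ be the product of the
Weil restrictions of the groups $GL_{l_i}$ from $k_{d_i}$ to $k$. Its roots are
the functions $t^{(i)}_a-t^{(i)}_b$, $a\ne b$, with multiplicity $d_i$.

If $d=(\La_s,\beta_i)$ is nonzero, it is a positive multiple of $d_i$. Hence
$G$ acts on the $k$-vector space $(k_d)^{l_i}$, with weights $t^{(i)}_a$ of
multiplicity $d$. Take this representation with the parameter $z_s$.

If $i<j$ and $d=-(\beta_i,\beta_j)$ is nonzero, it is a positive multiple of
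both $d_i$ and $d_j$. Hence $G$ acts on the $l_i\times l_j$ matrices over
$k_d$, with weights $t^{(i)}_a-t^{(j)}_b$ of multiplicity $d$. Take this
representation with the parameter $0$.

The resulting master function equals \eqref{KM} up to sign.
\end{proof}

If $\mathfrak g$ is finite-dimensional and $\sum_s\La_s-\sum_il_i\beta_i$ is
dominant, then the critical set of \eqref{KM} is finite \cite[Lemma 2.1]{MV1}.
So Corollary \ref{cor KM} contains the conjecture of \cite[Appendix B]{MTV1}
for all simple Lie algebras. We do not claim this case as new, in view of
\cite{FFR, R}. Combined with the reductions in Sections 1 and 2 of \cite{MTV1},
the case of type $A$ gives another proof that a space of polynomials whose
Wronskian has only real roots has a real basis.

\subsection{Reduction of Theorem \ref{main finite} to an inequality}
\label{reduction}
Let $\HH$ be the multiset of the affine functions in \eqref{master}. Put
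$a_h=1$ for the functions $h=\rho-z_s$, and $a_h=-1$ for the roots $h=\al$. We
write the linear part $dh$ as a column vector, and $Q$ as a matrix. Let $Y(t)$
be the gradient of $\log\Phi$. For $t,u\in U$, set
$$
M(t,u)\ =\ Q\,+\,\sum_{h\in\HH}a_h\,\frac{dh\;dh^{\top}}{h(t)\,h(u)}\ ,
\qquad
K(t,u)\ =\ \sum_{w\in W}\det M(t,wu)\,.
$$
Since $Y(t)=\xi+Qt-\sum_ha_h\,dh/h(t)$, we have
\begin{equation}
\label{difference}
Y(t)-Y(u)\,=\,M(t,u)\,(t-u)\,,\qquad \det M(t,t)\,=\,\Hess(t)\,.
\end{equation}
In particular,
\begin{equation}
\label{orth}
\det M(t,u)=0\quad\text{if $t$ and $u$ are distinct critical points.}
\end{equation}

Denote by $\RR$ the space of rational functions on $V_\C$ which have real
coefficients and are regular on $U$.

\begin{theorem}
\label{squares}
There are $f_1,\dots,f_m\in\RR$ such that
$K(t,u)=\sum_{i=1}^mf_i(t)f_i(u)$.
\end{theorem}

To obtain Theorem \ref{main finite} from Theorem \ref{squares} we need one fact
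from commutative algebra.

\begin{lem}[\cite{Wi}, see also \cite{SRS}]
\label{socle}
Let $Y_1,\dots,Y_r\in\C[[x_1,\dots,x_r]]$ generate an ideal $J$ of finite
codimension, and let $Y_i=\sum_jM_{ij}x_j$ with power series $M_{ij}$. Then
$\det(M_{ij})\notin J$.
\end{lem}

Let $u$ be an isolated critical point. In the ring of power series in $t-u$,
the components of $Y(t)$ generate an ideal $J$ of finite codimension. The
stabilizer of $u$ in $W$ is trivial, because it fixes a real linear combination
of $\operatorname{Re}u$ and $\operatorname{Im}u$ at which no root vanishes.

By \eqref{difference}, $Y(t)=M(t,wu)(t-wu)$ for all $w\in W$. If $w\ne1$, then
some coordinate of $t-wu$ is an invertible power series, and Cramer's rule
gives $\det M(t,wu)\in J$. For $w=1$, Lemma \ref{socle} gives
$\det M(t,u)\notin J$. Therefore the function $K(\,\cdot\,,u)$ is not
identically zero. Hence some $f_i(u)$ is nonzero, and
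$$
\sum_{w\in W}\det M(u,w\bar u)\ =\ K(u,\bar u)\ =\ \sum_i|f_i(u)|^2\ >\ 0\,.
$$
All the points $w\bar u$ are critical. By \eqref{orth}, only a term with
$w\bar u=u$ can be nonzero. So such a $w$ exists, it is unique, and the sum
equals $\Hess(u)$. Thus Theorem \ref{squares} implies Theorem
\ref{main finite}.

\medskip

For $Q=0$, the function $\det M(t,u)$ is, up to sign, the contravariant form of
the arrangement \cite{SV} evaluated on the special vectors of \cite{V3}. Its
relation to the Hessian and property \eqref{orth} appear in \cite{MV2, V3}. The
local algebra of a critical point is used in \cite{V4} to show that such vectors
do not vanish. The new statement is Theorem \ref{squares}. In the Gaudin model
it reflects the positivity of the Shapovalov form on finite-dimensional
modules.

\subsection{Structure of the paper}
In Section \ref{chambers} we study a bilinear form on the span of the chambers
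of a real arrangement. The form depends on a parameter $v\in(0,1)$.

In Section \ref{positivity} we show that for the arrangement $\HH$ this form is
positive semidefinite on $W$-invariant vectors. We do this first when $v^{-2}$
is the order of a suitable finite field, and then, using Section
\ref{chambers}, for all $v$. The limit $v\to1$ gives Theorem \ref{squares}.

The two appendices are not needed for the proofs of the theorems above.

\section{The bilinear form on chambers}
\label{chambers}

\subsection{The Varchenko form}
Consider a finite set of hyperplanes in a real affine space $E$. They divide
$E$ into relatively open convex {\it faces}. The open faces are {\it chambers}.
Attach a variable $b_H$ to every hyperplane $H$. For chambers $C,D$, let
$\bra C,D\ket$ be the product of the $b_H$ over the hyperplanes separating $C$
from $D$. Extend this pairing bilinearly, and let $B$ be its matrix.

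\begin{theorem}[\cite{V1}]
\label{det}
The determinant of $B$ is a product of factors $1-\mu^2$, where each $\mu$ is a
nonempty product of distinct variables $b_H$.
\end{theorem}

\subsection{The inversion operator}
For a face $F$ and a chamber $C$, let $FC$ be the chamber which one enters by
moving slightly from a point of $F$ towards a point of $C$. It lies on the same
side of $H$ as $C$ if $F\subset H$, and on the same side as $F$ otherwise.
Define a linear operator $A$ on the span of the chambers by
$$
AC\ =\ \sum_F\ (-1)^{\operatorname{codim}F}\ \bra C,FC\ket^{-1}\ FC\,.
$$
Its entries are Laurent polynomials in the $b_H$. The next lemma is a variant
of the Witt identities, cf.~\cite{AM}.

\begin{lem}
\label{inversion}
For any chambers $C,D$ we have $\bra AC,D\ket=\bra C,D\ket^{-1}$.
\end{lem}

\begin{proof}
Let $\Sigma$ be the set of hyperplanes separating $C$ from $D$. For
$H\in\Sigma$, let $H^+$ be the open half-space containing $D$. Consider the
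ratio $\bra FC,D\ket/\bra C,FC\ket$. A hyperplane outside $\Sigma$ contributes
the factor $1$. A hyperplane $H\in\Sigma$ contributes $b_H^{-1}$ if
$F\subset H^+$, and $b_H$ otherwise. Write $b_H^{-1}=b_H+(b_H^{-1}-b_H)$ and
expand. We get
$$
\bra AC,D\ket\ =\ \sum_{I\subset\Sigma}\ \prod_{H\in\Sigma\setminus I}b_H\
\prod_{H\in I}(b_H^{-1}-b_H)\ \sum_{F\subset P_I}(-1)^{\operatorname{codim}F}\,,
$$
where $P_I=\bigcap_{H\in I}H^+$ and $P_\emptyset=E$. The set $P_I$ is open,
convex, and contains $D$. Its Euler characteristic with compact supports is
therefore $(-1)^{\dim E}$, so the inner sum equals $1$. The total is
$\prod_{H\in\Sigma}b_H^{-1}$.
\end{proof}

\begin{lem}
\label{spectrum}
There are Laurent monomials $\mu_1,\dots,\mu_m$ in the variables $b_H$ such
that $\det(1-XA^2)=\prod_i(1-X\mu_i^2)$.
\end{lem}

\begin{proof}
Place $E$ in a vector space as an affine hyperplane not containing $0$.
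Consider the linear spans of our hyperplanes, together with the linear
hyperplane parallel to $E$. Attach a new variable $c$ to the last one. The
chambers of this arrangement are the cones over the chambers in $E$ and their
negatives. Let $\pi=\prod_Hb_H$. The pairing of the cone over $C$ with the
negative of the cone over $D$ is $c\pi\bra C,D\ket^{-1}$. By Lemma
\ref{inversion}, the determinant of the form of the new arrangement is
$$
\det\begin{pmatrix}B&c\pi BA\\ c\pi BA&B\end{pmatrix}
\ =\ (\det B)^2\,\det(1-c^2\pi^2A^2)\,.
$$
Factor the left side by Theorem \ref{det}. Setting $c=0$ shows that the product
of the factors not involving $c$ is $(\det B)^2$. Hence
$\det(1-c^2\pi^2A^2)$ is a product of factors $1-c^2\nu^2$, with monomials
$\nu$ in the $b_H$. Put $X=c^2\pi^2$.
\end{proof}

\subsection{Signed arrangements}
{\it A signed arrangement} $(\HH,W)$ in a Euclidean vector space $V$ consists of
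\begin{enumerate}
\item[$\bullet$] a finite multiset $\HH$ of nonconstant affine functions $h$,
each with a sign $a_h=\pm1$,
\item[$\bullet$] a finite group $W$ of orthogonal linear maps such that
$h\mapsto h\circ w$ preserves $\HH$ and the signs for every $w\in W$.
\end{enumerate}
Let $\CC$ be the real span of the chambers cut out by the zero sets of the
functions $h$. For $v\in(0,1)$, define a $W$-invariant form on $\CC$ by
$$
\bra C,D\ket\,=\,v^{d(C,D)}\,,
$$
where $d(C,D)$ is the sum of the $a_h$ over all $h\in\HH$ which have opposite
signs on $C$ and $D$. This is the Varchenko form with every $b_H$ specialized
to an integer power of $v$.

We say that $(\HH,W)$ is {\it positive at} $v$ if the form is positive
semidefinite on the subspace $\CC^W$ of invariant vectors. On the whole of
$\CC$ the form is usually indefinite.

\subsection{Central arrangements and their slices}
\label{slices}
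Assume that all $h\in\HH$ are linear, and that $W$ fixes a nonzero vector $p$.
Those of the functions $x\mapsto h(p+x)$ on $p^\perp$ which are not constant
form a signed arrangement with the group $W$. We call it {\it the slice}, and
denote the span of its chambers by $\CC_1$.

For a chamber $C$ of the slice, let $C^+$ be the chamber of $\HH$ containing
$p+C$, and let $C^-$ be the chamber opposite to $C^+$. This defines two
$W$-equivariant linear maps $\CC_1\to\CC$, $x\mapsto x^\pm$. Every chamber of
$\HH$ has the form $C^+$ or $C^-$. By averaging, every element of $\CC^W$ has
the form $x^++y^-$ with $x,y\in\CC_1^W$.

Let $A$ be the inversion operator of the slice. Put $a=\sum_{h\in\HH}a_h$ and
$T=v^aA$. The operator $T$ commutes with $W$, and its entries are Laurent
polynomials in $v$. We have $d(C^+,D^-)=a-d(C,D)$. So Lemma \ref{inversion}
gives
\begin{equation}
\label{T}
\bra x^+,y^+\ket=\bra x^-,y^-\ket=\bra x,y\ket\,,\qquad
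\bra x^+,y^-\ket=\bra Tx,y\ket=\bra x,Ty\ket
\end{equation}
for all $x,y\in\CC_1$.

\begin{lem}
\label{transfer}
Assume that the slice is positive at all $v\in(0,1)$, and that $(\HH,W)$ is
positive at infinitely many $v\in(0,1)$. Then $(\HH,W)$ is positive at all
$v\in(0,1)$.
\end{lem}

\begin{proof}
Let $E_v$ be the quotient of $\CC_1^W$ by the radical of the form. It is a
Euclidean space, and $T$ induces a symmetric operator on it. By \eqref{T},
$$
\bra x^++y^-,\,x^++y^-\ket\ =\ \bra x,x\ket+\bra y,y\ket+2\,\bra Tx,y\ket\,.
$$
Hence $(\HH,W)$ is positive at $v$ if and only if all eigenvalues of $T^2$ on
$E_v$ are at most $1$.

By Lemma \ref{spectrum}, there is a finite set $Z\subset\Z$, independent of
$v$, such that every nonzero eigenvalue of $T^2$ on $\CC_1$ equals $v^{2e}$ for
some $e\in Z$. Put
$$
g_v(X)\ =\ X\prod_{e\in Z,\ e\geq0}(X-v^{2e})\,.
$$
The operator $T^2$ is diagonalizable on $E_v$, and $v^{2e}\leq1$ exactly when
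$e\geq0$. Therefore $(\HH,W)$ is positive at $v$ if and only if $g_v(T^2)$
vanishes on $E_v$, that is,
$$
\bra g_v(T^2)\,x,\,y\ket\,=\,0\qquad\text{for all }\ x,y\in\CC_1^W\,.
$$
For fixed $x$ and $y$, the left side is a Laurent polynomial in $v$. It has
infinitely many zeros, so it is identically zero.
\end{proof}

\subsection{From local to global positivity}
Let $(\HH,W)$ be any signed arrangement, and $p\in V$. {\it The localization}
$(\HH_p,W_p)$ consists of the linear functions $x\mapsto h(p+x)$ for the
$h\in\HH$ with $h(p)=0$, and of the stabilizer $W_p$ of $p$. If $p\ne0$, then
Section \ref{slices} applies to the localization and the vector $p$.

\begin{lem}
\label{gluing}
If all localizations of $(\HH,W)$ are positive at $v$, then $(\HH,W)$ is
positive at $v$.
\end{lem}

The proof sorts the chambers by their points nearest to the origin, in the
manner of the Morse stratification in invariant theory \cite{K}.

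\begin{proof}
Let $\CC(p)\subset\CC$ be the span of the chambers whose closures contain $p$.
These chambers correspond bijectively to the chambers of $\HH_p$. The bijection
respects the forms and the action of $W_p$.

For $p\neq0$, let $\Pi_p$ be the open half-space $\{x:(x-p,p)<0\}$. Let
$\mathcal M_p$ be the space of vectors in $\CC(p)$ orthogonal to every chamber
which meets $\Pi_p$. Put $\mathcal M_0=\CC(0)$. Clearly
$w\mathcal M_p=\mathcal M_{wp}$.

The spaces $\mathcal M_p$ are pairwise orthogonal. Indeed, if $p'\ne p$ and
$|p'|\leq|p|$, then $p'\in\Pi_p$, and so every chamber in $\CC(p')$ meets
$\Pi_p$.

For a chamber $C$, let $p(C)$ be the point of its closure nearest to $0$. Let
$P$ be the finite $W$-stable set of all such points. We show by induction on
$|p(C)|$ that $C\in\sum_{p\in P}\mathcal M_p$. This is clear if $p(C)=0$.

Let $p=p(C)\neq0$. By convexity, $C$ does not meet $\Pi_p$. So, as a chamber of
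$\HH_p$, it has the form $x^+$ for a chamber $x$ of the slice of $\HH_p$. Put
$$
c\ =\ x^+-(Tx)^-\ \in\ \CC(p)\,.
$$
By \eqref{T}, $c$ is orthogonal to all chambers of $\HH_p$ of the form $y^-$.
Let $D$ be a chamber of $\HH$ which meets $\Pi_p$. The translate of $D$ by $-p$
lies in such a chamber $y^-$. A hyperplane not containing $p$ has all chambers
of $\CC(p)$ on the same side. Hence the linear functions
$\bra\,\cdot\,,D\ket$ and $\bra\,\cdot\,,y^-\ket$ on $\CC(p)$ differ by a
nonzero constant factor, and $\bra c,D\ket=0$. Thus $c\in\mathcal M_p$. Every
chamber occurring in $(Tx)^-$ contains points nearer to $0$ than $p$. This
completes the induction.

Now let $x\in\CC^W$. Write $x=\sum_{p\in P}x_p$ with $x_p\in\mathcal M_p$.
After replacing $x_p$ with $|W|^{-1}\sum_ww^{-1}x_{wp}$, we may assume that
$x_p$ is $W_p$-invariant. Then
$\bra x,x\ket=\sum_p\bra x_p,x_p\ket\geq0$.
\end{proof}

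\section{Positivity}
\label{positivity}

\subsection{Admissible arrangements}
Let $k,G,S,V,W,R$ and $N_s,z_s$ be as in Section \ref{finite fields}. Let
$V'\subset V$ be a subspace containing all coroots. It is stable under $W$.
Restrict to $V'$ the multiset $\HH$ of Section \ref{reduction}, and discard the
functions which become constant. No root is discarded. We call the resulting
signed arrangement in $V'$ {\it admissible}.

\begin{lem}
\label{closed}
The localization of an admissible arrangement at any point $p\in V'$ is
admissible. If $p\ne0$, then its slice is admissible too.
\end{lem}

\begin{proof}
Let $L\subset G$ be the Levi subgroup which contains $S$ and whose roots are
the $\al\in R$ with $\al(p)=0$. It is the centralizer of a subtorus of $S$.
Hence it is a connected reductive group over $k$ with the maximal split torus
$S$. Its Weyl group is $W_p$. Let $N_s'\subset N_s$ be the sum of the weight
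spaces with $\rho(p)=z_s$. This subspace is stable under $L$.

The localization is the admissible arrangement in $V'$ defined by $L$, the
representations $N'_s$, and zero parameters. Its slice is the admissible
arrangement in $V'\cap p^\perp$ defined by $L$, the same representations, and
the parameters $-z_s$.
\end{proof}

\subsection{Counting points}
For any signed arrangement, consider the matrix
\begin{equation}
\label{symmetrized}
\Gamma(C,D)\ =\ \sum_{w\in W}\bra C,wD\ket\ =\
\frac1{|W|}\,\Bigl\bra\,\sum_{w\in W}wC,\ \sum_{w\in W}wD\Bigr\ket\,.
\end{equation}
The arrangement is positive at $v$ if and only if $\Gamma$ is positive
semidefinite.

\begin{lem}
\label{count}
An admissible arrangement is positive at infinitely many $v\in(0,1)$.
\end{lem}

For quivers, the computation below is that of Green's form on the Hall algebra
\cite{Gr}. The subspaces $N_C$ for a general pair $(G,N)$ are used, for
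instance, in \cite{We}.

\begin{proof}
Let $q=|k|$ and $v=q^{-1/2}$. In this proof, groups and vector spaces stand for
their sets of $k$-points whenever we count.

The group $G$ is quasi-split, so the centralizer of $S$ is a maximal torus. For
a chamber $C$, let $B_C\supset S$ be the Borel subgroup whose roots are
positive on $C$. Let $N=N_1\oplus\dots\oplus N_n$. Let $N_C\subset N$ be the
sum, over all $s$, of the weight spaces of $N_s$ whose weight $\rho$ satisfies
$\rho>z_s$ on $C$. The subspace $N_C$ is stable under $B_C$. Define a real
function on the finite set $N$ by
$$
\phi_C\ =\ q^{-(\dim N_C)/2}\sum_{g\in G/B_C}\mathbf 1_{gN_C}\,,
$$
where $\mathbf 1$ denotes the indicator function. The number $\kappa=|G/B_C|$
does not depend on $C$, and
$$
\sum_{\nu\in N}\phi_C(\nu)\,\phi_D(\nu)\ =\
\kappa\;q^{-(\dim N_C+\dim N_D)/2}\sum_{g\in G/B_D}|N_C\cap gN_D|\,.
$$

We evaluate the last sum by the Bruhat decomposition
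$G=\bigsqcup_{w\in W}B_C\,w\,B_D$. A representative of $w$ conjugates $B_D$ to
$B_{wD}$ and maps $N_D$ to $N_{wD}$. The number of cosets $gB_D$ in
$B_C\,w\,B_D$ is
$$
[B_C:B_C\cap B_{wD}]\,=\,q^{m(w)}\,,
$$
where $m(w)$ is the number of roots, with multiplicity, which are positive on
$C$ and negative on $wD$. For each of these cosets,
$|N_C\cap gN_D|=|N_C\cap N_{wD}|$.

Exactly $2m(w)$ roots have opposite signs on $C$ and $wD$. The number of
functions $\rho-z_s$ with this property is
$\dim N_C+\dim N_{D}-2\dim(N_C\cap N_{wD})$. The difference of the second
number and the first is $d(C,wD)$. Therefore
$$
\sum_{\nu\in N}\phi_C(\nu)\,\phi_D(\nu)\ =\
\kappa\sum_{w\in W}q^{-d(C,wD)/2}\ =\ \kappa\,\Gamma(C,D)\,.
$$
So $\kappa\Gamma$ is a Gram matrix, and the arrangement is positive at
$q^{-1/2}$.

The Frobenius automorphism acts on the character lattice of the centralizer of
$S$ with some finite order $e$. Over an extension of $k$ of degree
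$j\equiv1\pmod e$, the torus $S$ is still maximal split, and the signed
arrangement is unchanged. Hence it is positive at $q^{-j/2}$ for all such $j$.
\end{proof}

\subsection{Positivity for all values of the parameter}

\begin{theorem}
\label{all v}
Every admissible arrangement is positive at every $v\in(0,1)$.
\end{theorem}

\begin{proof}
We use induction on $\dim V'$, for all groups at once. If $\dim V'=0$, there is
one chamber and the statement is clear.

Let $\dim V'>0$. We may assume that all $z_s$ are nonzero. Indeed, $W$ acts
freely on the chambers, so we can choose a $W$-stable set consisting of one
point in each chamber. A small change of the $z_s$ does not change the signs of
the functions $h$ at these points. This gives a $W$-equivariant map, preserving
the forms, from $\CC$ to the span of the chambers of the perturbed arrangement.

By Lemma \ref{gluing}, it is enough to consider the localizations.

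The localization at $0$ consists of the roots only. The group $W$ is transitive
on its chambers, so the invariant vectors are the multiples of the sum of all
chambers. The pairing of this sum with itself is positive.

Let $p\neq0$. By Lemmas \ref{closed} and \ref{count}, the localization at $p$
is positive at infinitely many $v$. By Lemma \ref{closed} and the induction
hypothesis, its slice is positive at all $v$. By Lemma \ref{transfer}, the
localization is positive at all $v$.
\end{proof}

\subsection{Sign functions and rational functions}
Let $E$ be a Euclidean affine space of dimension $r$. For a sequence
$I=(h_1,\dots,h_j)$ of nonzero affine functions on $E$, put
$\eps_I=\sgn h_1\cdots\sgn h_j$. If $j<r$, put $\om_I=0$. If $j=r$, put
$$
\om_I\ =\ \frac{|\det(dh_1,\dots,dh_r)|}{h_1\cdots h_r}\ ,
$$
where the determinant is taken in orthonormal coordinates. The following lemma
is a form of the correspondence of Varchenko and Gelfand between Heaviside
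functions and logarithmic forms \cite{VG}. We include a proof.

\begin{lem}
\label{VG}
Let $I$ run over finitely many sequences of length at most $r$. If
$\sum_Ic_I\eps_I=0$ almost everywhere, then $\sum_Ic_I\om_I=0$.
\end{lem}

\begin{proof}
We use induction on $r$. For $r=0$ the only sequence is empty, and
$\eps_\emptyset=\om_\emptyset=1$.

Let $r>0$. If $I$ contains a constant or two proportional functions, then
$\eps_I=\pm\eps_{I'}$ almost everywhere for a shorter sequence $I'$, and
$\om_I=\om_{I'}=0$. So we may assume that no $I$ is of this kind. Neither
$\eps_I$ nor $\om_I$ depends on the order of the sequence. If one member of $I$
is multiplied by a real $\lambda\ne0$, then both are multiplied by
$\sgn\lambda$.

Let $H=\{h=0\}$ be a hyperplane, with $|dh|=1$. We may write every sequence
containing a multiple of $h$ in the form $(h,J)$. The jump of
$\sum c_I\eps_I$ across $H$ is $2\sum_Jc_{(h,J)}\,\eps_{J|_H}$, so this sum
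vanishes almost everywhere on $H$. By induction,
$\sum_Jc_{(h,J)}\,\om_{J|_H}=0$. The last sum is the restriction to $H$ of
$h\sum_Ic_I\om_I$. Hence $\sum_Ic_I\om_I$ has no pole along $H$.

Since $H$ is arbitrary, $\sum_Ic_I\om_I$ is a polynomial. It tends to zero
along a generic line, so it is zero.
\end{proof}

\subsection{Proof of Theorem \ref{squares}}
Call a symmetric element of $\RR\otimes\RR$ {\it positive} if it has the form
$\sum_if_i\otimes f_i$. Evaluations at real points of $U$ span the dual of any
finite-dimensional subspace of $\RR$. So a symmetric element $K'$ is positive
if and only if the matrix $(K'(x_i,x_j))$ is positive semidefinite for every
finite set of real points $x_i\in U$. This condition is preserved by pointwise
limits. Since $\det M(t,u)=\det M(u,t)=\det M(wt,wu)$, the function $K$ is a
symmetric element of $\RR\otimes\RR$. We have to show that it is positive.

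First let $Q=0$. Put $\tau=(1-v)/(1+v)$. Then
$(1-a_h\tau)/(1+a_h\tau)=v^{a_h}$, and hence
$$
\bra C,D\ket\ =\ \prod_{h\in\HH}
\frac{1+a_h\tau\,\sgn h(C)\,\sgn h(D)}{1+a_h\tau}\ .
$$
Below, $I$ runs over the subsets of $\HH$, with repeated functions treated as
distinct, and $a_I=\prod_{h\in I}a_h$. Regard the matrix $\Gamma$ of
\eqref{symmetrized} as an element of the tensor square of the space of
functions on chambers. Up to a positive factor, it equals
\begin{equation}
\label{expansion}
\sum_{w\in W}\ \sum_I\ \tau^{|I|}\,a_I\ \eps_I\otimes(\eps_I\circ w)\,.
\end{equation}
By Theorem \ref{all v} with $V'=V$, for every $\tau\in(0,1)$ the tensor
\eqref{expansion} is a sum of tensors of the form $\psi\otimes\psi$.

By Lemma \ref{VG}, there is a linear map $\Omega$ from the space of functions
on chambers to $\RR$ such that $\Omega(\eps_I)=\om_I$ whenever $|I|\leq r$. Fix
one such map. Since $W$ is orthogonal and preserves $\HH$, we also have
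$\Omega(\eps_I\circ w)=\om_I\circ w$ for $|I|\leq r$.

Apply $\Omega\otimes\Omega$ to \eqref{expansion}. The result is positive, and
the terms with $|I|<r$ disappear. Divide by $\tau^r$ and let $\tau\to0$. We
find that
$$
\sum_{w\in W}\ \sum_{|I|=r}\ a_I\ \om_I(t)\,\om_I(wu)
$$
is positive. By the Cauchy--Binet formula, the inner sum is $\det M(t,wu)$. So
$K$ is positive when $Q=0$.

Now let $N_0$ be a representation of $G$, and put
$Q_{N_0}=\sum_{\rho\in\wt N_0}\rho\,\rho^{\top}$. Let $c>0$. Add $m$ copies of
$N_0$ to the data, each with the parameter $\sqrt{m/c}$. As $m\to\infty$, their
contribution to $M(t,u)$ tends to $c\,Q_{N_0}$ for fixed $t,u$. Hence $K$ is
positive for every $Q$ in the closed convex cone spanned by the forms
$Q_{N_0}$.

This cone contains all invariant positive semidefinite forms. Indeed,
$V=V^W\oplus V_1\oplus\dots\oplus V_j$, where the $V_i$ correspond to the
almost simple factors of $G$ over $k$, and are pairwise nonisomorphic
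irreducible reflection representations. An invariant form is the sum of a form
on $V^W$ and of multiples of the inner products on the $V_i$. The Lie algebra
of the $i$-th factor, taken as $N_0$, gives a positive multiple of the inner
product on $V_i$. The characters of $G$ over $k$ form a lattice of full rank in
the dual of $V^W$. Their squares span a dense subcone of the cone of positive
semidefinite forms on $V^W$.

This completes the proof of Theorem \ref{squares}, and hence of Theorems
\ref{main finite} and \ref{main}. \qed

\section{Appendix A}

We keep the notation of Sections \ref{finite fields} and \ref{reduction}.

\subsection{Finiteness of the critical set}
Part (ii) of the next lemma adapts the argument of \cite[Lemma 2.1]{MV1}.

\begin{lem}
\label{finite}
The master function has finitely many critical points in each of the following
cases.
\begin{enumerate}
\item[(i)] The form $Q$ is positive definite.
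\item[(ii)] $\xi=0$, $Q=0$, and $\sum_{h:\,dh(x)\neq0}a_h\ne0$ for every
nonzero $x\in V$.
\end{enumerate}
The last condition holds, for example, if more than $|R|$ of the
representations $N_s$ are faithful.
\end{lem}

\begin{proof}
The critical set is an algebraic subset of $U$. If it is infinite, then it is
unbounded, and there are critical points $t^m$ with $|t^m|\to\infty$ and
$t^m/|t^m|\to e\in V_\C$. Let $X\subset V$ be the common kernel of those $dh$
which vanish at $e$. Then $e,\bar e\in X_\C$. For every $h$ we have
$h(t^m)/|t^m|\to dh(e)$.

In case (i), evaluate the covector $Y(t^m)=0$ on $\bar e/|t^m|$. The limit is
$Q(e,\bar e)>0$, a contradiction.

In case (ii), evaluate it on the orthogonal projection of $t^m$ to $X_\C$. In
the limit we get $\sum_{h:\,dh(e)\ne0}a_h=0$. For a generic $x\in X$, the
conditions $dh(x)\neq0$ and $dh(e)\ne0$ are equivalent. This is again a
contradiction.

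For the last statement, note that a faithful representation has a weight which
does not vanish at a given $x\ne0$.
\end{proof}

\subsection{Bethe vectors}
Choose the functions in Theorem \ref{squares} to be linearly independent, and
put $f=(f_1,\dots,f_m)$. Each $f_i$ is then a linear combination of functions
$K(\,\cdot\,,u)$, and so is $W$-invariant. By analogy with the Gaudin model,
call the value of $f$ at a critical point {\it a Bethe vector}.

\begin{cor}
The Bethe vector of an isolated critical point $t$ is a nonzero vector of
$\R^m$ of squared length $\Hess(t)$. The Bethe vectors of different orbits of
isolated critical points are orthogonal. In particular, there are at most $m$
such orbits.
\end{cor}

\begin{proof}
By Theorem \ref{main finite}, $\overline{f(t)}=f(\bar t)=f(t)$ and
$\Hess(t)>0$. The scalar product of $f(t)$ and $f(u)$ is $K(t,u)$. Now use
\eqref{difference} and \eqref{orth}.
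\end{proof}

\section{Appendix B}

In Theorem \ref{main} one cannot replace the denominator of $\Phi$ by an
arbitrary $W$-invariant product of real affine functions. For the group
$SL_2\times SL_2$, consider
$$
e^{t_1^2+t_2^2}\ \frac{t_1^2\,t_2^2}{t_1^2-t_2^2}\ .
$$
This function has finitely many critical points. Among them are the points with
$t_1^2=(-1+i)/2$ and $t_2^2=(-1-i)/2$, whose orbits are not stable under
conjugation. Here $W$ permutes the factors $t_1\pm t_2$ only up to sign. The
representation $\C^2\otimes\C^2$ gives the square of this denominator, and then
Theorem \ref{main} applies.

We expect that only the action on the factors matters. Let $W$ be any finite
group generated by reflections in a Euclidean space $V$. Let $\delta$ be the
product of linear equations of its mirrors. Let $\mathcal L$ be a finite
multiset of nonconstant real affine functions, stable under
$\ell\mapsto\ell\circ w$ for all $w\in W$.

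\begin{conj}
\label{coxeter}
Every isolated critical point $t$ of $\delta^2/\prod_{\ell\in\mathcal L}\ell$,
outside the zeros of $\delta$ and of the functions $\ell$, is nondegenerate and
satisfies $\bar t\in Wt$.
\end{conj}

Theorem \ref{main} proves this when $W$ is a Weyl group and $\mathcal L$ comes
from representations. We do not have a proof in general. The only step of our
argument which does not carry over is Lemma \ref{count}. Conjecture
\ref{coxeter} would follow if, for every pair $(W,\mathcal L)$, the
corresponding signed arrangement were positive at infinitely many $v\in(0,1)$.

\end{document}
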